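# Asymptotic completeness of Rayleigh scattering for massless bosons: the renormalized Nelson model and non-relativistic QED

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove asymptotic completeness below the ionization threshold for the ultraviolet renormalized massless Nelson model and for the standard model of non-relativistic quantum electrodynamics. The coupling constant and the number of particles are arbitrary. There is no infrared cutoff, no Fermi golden rule condition, and no assumption on the number of soft bosons.

## 1. Results

### Setting

Let $\mathcal F$ be the boson Fock space over $\mathfrak h=L^2(\mathbb R^3)$, or over $L^2(\mathbb R^3\times\{1,2\})$ for photons, with vacuum $\Omega_0$ and number operator $N$. Put
$$\omega=|k|,\quad H_f=d\Gamma(\omega),\quad f_t=e^{-it\omega}f,\quad \Phi(f)=a^*(f)+a(f),\quad W(f)=e^{a^*(f)-a(f)}.$$
Polar coordinates, $f\mapsto\omega f(\omega\sigma)$, identify $\mathfrak h$ with $L^2((0,\infty);\mathfrak g)$, where $\mathfrak g=L^2(S)$ and $S=S^2$ or $S^2\times\{1,2\}$. Let $\mathfrak h_0=C_c^\infty((0,\infty);\mathfrak g)$. Supports of boson wave functions refer to the variable $\omega$. The particle positions are $x=(x_1,\dots,x_n)\in\mathbb R^{3n}$, and $g\in\mathbb R$ is the coupling constant.

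**The Nelson model.** Let $V$ be Kato decomposable, let $v_x(k)=g|k|^{-1/2}\sum_le^{-ik\cdot x_l}$, and for $\kappa\in\mathbb N$ let
$$H_\kappa=-\tfrac12\Delta+V+H_f+\Phi(1_{|k|<\kappa}v_x)+ng^2\int_{|k|<\kappa}\frac{dk}{|k|(|k|+k^2/2)}$$
on $L^2(\mathbb R^{3n})\otimes\mathcal F$. Put $\beta_x=v_x/(|k|+k^2/2)$. Matte and Møller [MM, Thm. 2.4, Cor. 5.16, Thm. 6.6], extending Nelson [Ne], show that the $H_\kappa$ are bounded below uniformly in $\kappa$ and that the norm resolvent limits
$$H_{\rm N}=\lim_{\kappa\to\infty}H_\kappa,\qquad \widetilde H_{\rm N}=\lim_{\Lambda\downarrow0}W(1_{|k|\ge\Lambda}\beta_x)\,H_{\rm N}\,W(1_{|k|\ge\Lambda}\beta_x)^*$$
exist. These are the renormalized Nelson Hamiltonians in the Fock and in the non-Fock representation.

**Non-relativistic QED.** Let $V$ be real and infinitesimally $\Delta$-bounded, for example the Coulomb potential of a molecule with static nuclei. Let $\mathbf A(y)=\Phi(G_y)$ with $G_y=|k|^{-1/2}\xi(|k|)\,\mathbf e\,e^{-ik\cdot y}$. Here $\xi$ is a real Schwartz function and $\mathbf e=\mathbf e(\sigma)$ is a real transverse polarization vector. With $\pi_l=-i\nabla_l+g\mathbf A(x_l)$ and Pauli matrices $\mathbf s_l$, the Pauli–Fierz Hamiltonian is
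$$H_{\rm PF}=\sum_l\big(\pi_l^2+g\,\mathbf s_l\cdot\operatorname{curl}\mathbf A(x_l)\big)+V+H_f .$$
For every $g$ it is bounded below and self-adjoint on $D(-\Delta+H_f)$ [Hi, HH].

In either model, if $V$ is symmetric, one may restrict to fermionic or bosonic particles. The proofs do not change.

For each of these Hamiltonians $H$, put
$$\Sigma=\sup_{R>0}\ \inf\operatorname{spec}\big(H+R\,1_{|x|\le R}\big).$$
By IMS localization this is the usual ionization threshold [Gr]. For the Nelson model with $V(x)\to\infty$ one has $\Sigma=\infty$. We write
$$1_E=1_{(-\infty,E]}(H),\quad \mathcal H_E=\operatorname{Ran}1_E,\quad \mathcal D=\bigcup_{E<\Sigma}\mathcal H_E,\quad \psi_t=e^{-itH}\psi .$$

**Theorem 1.** *Let $H=\widetilde H_{\rm N}$ or $H=H_{\rm PF}$, with arbitrary $n$ and $g$.*

*(a) For $f\in\mathfrak h_0$ and $\psi\in\mathcal D$, the limits $a^\sharp_\pm(f)\psi=\lim_{t\to\pm\infty}e^{itH}a^\sharp(f_t)\psi_t$ exist, where $a^\sharp$ is $a$ or $a^*$. The scattering states*
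$$a_\pm^*(f_1)\cdots a_\pm^*(f_m)\phi,\qquad H\phi=E_\phi\phi,\quad f_i\in\mathfrak h_0,\quad E_\phi+\sum_i\max\operatorname{supp}f_i<\Sigma, \tag{1}$$
*are well defined for all $m\ge0$.*

*(b) For each $E<\Sigma$, the eigenvectors of $H$ in $\mathcal H_E$ span a finite-dimensional space.*

*(c) (Asymptotic completeness.) For either sign, the states (1) span a dense subspace of $\overline{\mathcal D}=\operatorname{Ran}1_{(-\infty,\Sigma)}(H)$.*

*(d) If $\eta$ is the state (1), then*
$$\lim_{M\to\infty}\limsup_{t\to\pm\infty}\big\|\eta_t-e^{-itE_\phi}a^*(f_{1,t})\cdots a^*(f_{m,t})1_{N\le M}\phi\big\|=0 .$$
*For every $\psi\in\overline{\mathcal D}$ the boson number is tight, uniformly in time:*
$$\lim_{M\to\infty}\sup_{t\in\mathbb R}\|1_{N>M}\psi_t\|=0.$$

Part (a) is standard, see [FGS1]. The main assertion is (c). It implies that, below $\Sigma$, the scattering operator is unitary and there is no singular continuous spectrum.

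For $g\ne0$, Nelson's original operator $H_{\rm N}$ is infrared singular, and for one particle it is known to have no ground state [HM]. Its dynamics differs from the one above by an explicit outgoing classical wave. Fix a real $\theta\in C_c^\infty((-1,1))$ equal to $1$ near $0$. For $0<\mu\le1$ put
$$c(k)=ng|k|^{-3/2}\theta(|k|/\mu),\qquad T=-\Phi(\omega c)+\|\omega^{1/2}c\|^2-2\operatorname{Re}\int c\,v_x\,dk,\qquad H^\mu=H_{\rm N}+T. \tag{2}$$
Although $c\notin\mathfrak h$ for $g\neq0$, we have $c_t-c\in\mathfrak h$.

**Theorem 2.** *The operator $H^\mu$ is unitarily equivalent to $\widetilde H_{\rm N}$, satisfies Theorem 1, and has the same threshold $\Sigma$ as $H_{\rm N}$. There are a real function $\vartheta$ and an isometry $Z_\mu$, defined on $\operatorname{Ran}1_{(-\infty,\Sigma)}(H_{\rm N})$, such that for every $\psi$ in this space*
$$\lim_{t\to\infty}\big\|e^{-itH_{\rm N}}\psi-e^{i\vartheta(t)}W(c_t-c)\,e^{-itH^\mu}Z_\mu\psi\big\|=0 .$$
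*If $\Sigma=\infty$, then $Z_\mu$ is unitary. In general, $1_{[\Sigma,\infty)}(H^\mu)Z_\mu\psi\to0$ as $\mu\downarrow0$.*

### Earlier results

Asymptotic completeness is known for massive bosons or with an infrared cutoff. This is due to Dereziński and Gérard [DG], to Fröhlich, Griesemer and Schlein [FGS2], and, for the confined renormalized massive Nelson model, to Ammari [Am]. Removing the infrared cutoff is the first of the main open problems listed in [FGS3].

For massless bosons without infrared cutoff, the best results I know are the following.

- Arai [Ar1] and Spohn [Sp] treated the harmonic oscillator in the dipole approximation and small perturbations of it.
- Gérard [Gé2] studied confined Nelson models with ultraviolet cutoff. Assuming a Mourre estimate, he proved completeness on a subspace of states with finitely many escaping bosons. It was not shown that this subspace is everything.
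- Faupin and Sigal [FS] proved completeness for $H_{\rm PF}$ at small coupling, under the Fermi golden rule and *assuming* a time-independent bound on the photon number.
- De Roeck and Kupiainen [DK] proved such a bound for weakly coupled spin-boson models satisfying the golden rule. This gave completeness for those models [DGK, FS].
- Georgescu, Gérard and Møller [GGM] proved local finiteness of the point spectrum for confined, linearly coupled models with ultraviolet cutoff.

To my knowledge, Theorem 1(c) is new for both models even at small coupling, and for the Nelson model even with an ultraviolet cutoff. We do not exclude excited eigenvalues, and (d) asserts tightness of $N$ rather than a bound on its moments.

### Idea of the proof

Let $P$ project onto the states in $\overline{\mathcal D}$ orthogonal to all outgoing scattering states, and suppose $P\neq0$. Let $E_*$ be the bottom of the spectrum of $H$ on $\operatorname{Ran}P$. Take a state close to $\operatorname{Ran}P$ with energy near $E_*$, wait a long time, and remove all bosons outside a large finite set of modes.

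This barely changes the expectation of $P$. The reason is that $P$ commutes with the asymptotic annihilation operators, and far from the particles these differ from the bare ones by an integrable error on outgoing bosons. The estimate uses a bound on the *density* of the bosons, not on their number. What remains lies essentially in a fixed finite-dimensional space. This is incompatible with the absence of an eigenvector at $E_*$ in $\operatorname{Ran}P$.

Several tools are borrowed: the radial boson coordinate [Gé2, GGM], the splitting of Fock space [DG], compactness from the pull-through formula [Gé1, GLL], the shift by $c$ [Ar2], and the Pauli–Fierz transformation [BFS2].

## 2. An abstract theorem

Let $\mathcal K$ and $\mathfrak g=L^2(S)$ be separable, and let $\mathfrak h=L^2((0,\infty);\mathfrak g)$. Write $k=(\omega,\sigma)$ and $dk=d\omega\,d\sigma$. Let $H$ be self-adjoint on $\mathcal H=\mathcal K\otimes\mathcal F$ with $E_0=\inf\operatorname{spec}H>-\infty$, and let $\Sigma\in(E_0,\infty]$. Assume the following for every $E<\Sigma$.

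**(H1)** $H_f^{1/2}1_E$ is bounded.

**(H2)** For each $\varepsilon>0$ there is a finite-rank orthogonal projection $\Pi_{\mathcal K}$ on $\mathcal K$ with $\|(1-\Pi_{\mathcal K})1_E\|\le\varepsilon$.

**(H3)** There are operators $j(k),j^\dagger(k):\mathcal D\to\mathcal H$ such that, for $f\in\mathfrak h_0$ and $\psi\in\mathcal D$,
$$\begin{aligned}e^{itH}a(f_t)\psi_t&=a(f)\psi-i\int_0^te^{irH}\int\overline{f_r(k)}\,j(k)\psi_r\,dk\,dr,\\ e^{itH}a^*(f_t)\psi_t&=a^*(f)\psi+i\int_0^te^{irH}\int f_r(k)\,j^\dagger(k)\psi_r\,dk\,dr.\end{aligned} \tag{3}$$
For $j^\sharp=j,j^\dagger$, the map $\omega\mapsto j^\sharp(\omega,\cdot)1_E$ is $C^3$ from $(0,\infty)$ to the Bochner space $L^2(S;\mathcal B(\mathcal H))$. For some fixed $\nu>1$,
$$\|\partial_\omega^mj^\sharp(\omega,\cdot)1_E\|\le C\omega^{\nu-m}\qquad(0<\omega\le1,\ 0\le m\le3).$$

**Theorem 3.** *Under (H1)–(H3), statements (a)–(d) of Theorem 1 hold.*

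Both of our models have $\nu=3/2$. Theorem 3 also applies, at every coupling, to spin-boson models whose form factor satisfies (H3). The weak coupling result [DGK] allows the more singular range $\nu>1/2$.

In the proof we may assume $\nu<2$. We prove (c) and (d) for $t\to+\infty$; the other sign is symmetric.

## 3. Asymptotic fields

Three integrations by parts in $\omega$ show that the $r$-integrands in (3) are $O(|r|^{-3})$, uniformly on the unit ball of $\mathcal H_E$. Hence $a_\pm^\sharp(f)$ exists on $\mathcal D$. By (H1),
$$\|a^\sharp_\pm(f)1_E\|\le C\|(1+\omega^{-1/2})f\|.$$
Passing to the limit shows that $a_\pm(f)$ and $a_\pm^*(f)$ are formally adjoint on $\mathcal D$, satisfy the canonical commutation relations as forms on $\mathcal D$, and obey
$$e^{-itH}a_\pm^\sharp(f)\psi=a_\pm^\sharp(f_t)\psi_t. \tag{4}$$

Suppose that $\psi$ has spectral support in a compact interval $I$, and that $f$ is supported in a compact interval $I'$. Apply the Paley–Wiener theorem to the right side of (4), as a function of $t$. It shows that $a_\pm^*(f)\psi$ has spectral support in $I+I'$ and that $a_\pm(f)\psi$ has spectral support in $I-I'$. This proves (a).

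If $\phi\in\mathcal D$ is an eigenvector, then $\|a_\pm(f)\phi\|=\lim\|a(f_t)\phi\|=0$ by the Riemann–Lebesgue lemma. By the commutation relations, the map
$$\phi\otimes a^*(f_1)\cdots a^*(f_m)\Omega_0\mapsto a_+^*(f_1)\cdots a_+^*(f_m)\phi$$
is therefore isometric, and $a_+(f)$ maps scattering states to finite sums of scattering states.

Let $\mathcal H_+$ be the closed span of the outgoing scattering states, and let $P$ be the orthogonal projection onto $\overline{\mathcal D}\ominus\mathcal H_+$. By (4), $P$ commutes with $H$. By construction, $H$ has no eigenvector in $\operatorname{Ran}P$. We must prove that $P=0$.

**Lemma 4.** *For $f\in\mathfrak h_0$ we have $a_+(f)P=Pa_+(f)$ on $\mathcal D$.*

*Proof.* Let $\psi\in\mathcal H_E\cap\operatorname{Ran}P$ with $E<\Sigma$, and let $\eta$ be an outgoing state (1). Since $a_+(f)\eta\in\mathcal H_+$, we get $a_+^*(f)\psi\perp\mathcal H_+$. Consequently $a_+(f)$ maps $\mathcal D\cap\mathcal H_+$ into $\mathcal H_+$.

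Next split $f,f_1,\dots,f_m$ by a partition of unity, so that in each resulting term the supports lie in intervals of total length less than $\Sigma-E$. For each term, $a_+^*(f)\eta$ either is a scattering state or has spectral support in $(E,\infty)$. In both cases it is orthogonal to $\psi$. Hence $a_+(f)\psi\in\operatorname{Ran}P$. ∎

## 4. Estimates in the radial coordinate

Fix $E\in(E_0,\Sigma)$. Constants may depend on $E$.

We regard $a\psi=(a(k)\psi)_k$ as a function of $\omega$ with values in $\mathfrak g\otimes\mathcal H$. Thus $\|Ka\psi\|^2=\langle\psi,d\Gamma(K^*K)\psi\rangle$ for one-boson operators $K$, and $a^*$ denotes the adjoint map from $\mathfrak h\otimes\mathcal H$ to $\mathcal H$. By (H1),
$$\|1_{\omega\ge\Lambda}\,a\,1_E\|\le C\Lambda^{-1/2}. \tag{5}$$

Extend $u\in\mathfrak h\otimes\mathcal H$ by zero to $\omega\le0$, and put $\check u(s)=(2\pi)^{-1/2}\int e^{i\omega s}u(\omega)\,d\omega$. With $\hat H=\omega+H$,
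$$(e^{-it\hat H}u)^\vee(s)=e^{-itH}\check u(s-t).$$
So $s<0$ describes incoming bosons and $s>0$ outgoing ones. Write $s_\pm=\max(\pm s,0)$ and $\langle s\rangle=(1+s^2)^{1/2}$.

Let $\varphi_\lambda(\omega)=\varphi(\omega/\lambda)$, $\lambda\in2^{\mathbb Z}$, be a smooth partition of unity on $(0,\infty)$, with $\varphi\geq0$ supported in $(1/2,2)$. Put $A_\lambda=\varphi_\lambda a$. All estimates below that involve powers of $\lambda$ are uniform for $\lambda$ bounded above.

Define operators $\mathcal H\to\mathfrak h\otimes\mathcal H$ by
$$J_\lambda(k)=\varphi_\lambda(\omega)j(k)1_E,\qquad J'_\lambda(k)=\varphi_\lambda(\omega)\big(j^\dagger(k)1_E\big)^*.$$
By (H3) and integration by parts,
$$\|\check J_\lambda(s)\|+\|\check J'_\lambda(s)\|\le C\lambda^{1+\nu}\langle\lambda s\rangle^{-3}. \tag{6}$$
Put
$$D_\lambda^\pm(s)=i\int_0^{\pm\infty}e^{irH}\check J_\lambda(s+r)e^{-irH}\,dr,$$
and define $D_\lambda'^{\pm}(s)$ in the same way from $J'_\lambda$. Then
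$$\|D_\lambda^\pm(s)\|+\|D_\lambda'^{\pm}(s)\|\le C\lambda^\nu\langle\lambda s_\pm\rangle^{-2}. \tag{7}$$

The first equation in (3) says that
$$e^{it\hat H}A_\lambda e^{-itH}1_E=A_\lambda1_E-i\int_0^te^{ir\hat H}J_\lambda e^{-irH}\,dr. \tag{8}$$
By (5) the left side is bounded uniformly in $t$. As $t\to\pm\infty$ it converges weakly to the bounded operator $A_\lambda^\pm$ given by $\langle f\otimes\phi,A^\pm_\lambda\psi\rangle=\langle\phi,a_\pm(\varphi_\lambda f)1_E\psi\rangle$. For $\psi\in\mathcal H_E$ we obtain
$$(A_\lambda\psi)^\vee(s)=(A_\lambda^\pm\psi)^\vee(s)+D_\lambda^\pm(s)\psi,\qquad A_\lambda^\pm\psi_t=e^{-it\hat H}A_\lambda^\pm\psi. \tag{9}$$
By Section 3, $A_\lambda^\pm$ annihilates eigenvectors, and $A_\lambda^\pm=0$ for $\lambda>\lambda_0:=2(E-E_0)$.

Fix $\rho\in C_c^\infty(\mathbb R;[0,1])$ with $\rho(\omega)=1$ on $[0,3\lambda_0]$. Define the possibly infinite norm
$$\|w\|_*=\int_{\mathbb R}\langle s_+\rangle^{-\nu}\,\|(\rho w)^\vee(s)\|\,ds+\|(1-\rho)w\|.$$
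Contractions acting on the second factor of $\mathfrak h\otimes\mathcal H$ do not increase this norm. Since $\nu>1$, distant outgoing radiation of bounded density has small $*$-norm, however many bosons it contains.

### Commuting $P$ with the bare field

Let $\mathcal H'=\mathcal H\otimes\mathcal F$ and $H'=H\otimes1+1\otimes H_f$. We identify $\mathcal H$ with $\mathcal H\otimes\Omega_0$. The operators $a,N,P,1_E$, and those defined above, act on the first factor.

**Lemma 5.** *Let $F\in C_c^\infty((-\infty,E))$ be real and let $Q\in\{1,P\}$. Put*
$$X=QF(H'),\qquad \hat X=QF(\omega+H'),\qquad R_\lambda=A_\lambda X-\hat XA_\lambda.$$
*For $\Psi\in D(N^{1/2})\subset\mathcal H'$,*
$$\|(R_\lambda\Psi)^\vee(s)\|\le C_F\lambda^\nu\langle\lambda s_+\rangle^{-2}\|\Psi\|. \tag{10}$$
*If $Q=1$, then $s_+$ may be replaced by $s$. Moreover, for $w\in\mathfrak h\otimes1_{N\le M}\mathcal H'$,*
$$|\langle a^*w,X\Psi\rangle-\langle w,\hat Xa\Psi\rangle|\le C_F\|w\|_*\|\Psi\|, \tag{11}$$
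*with $C_F$ independent of $M$.*

*Proof.* Write $F(y)=\int\hat F(\tau)e^{-i\tau y}d\tau$. Since $H_f\ge0$ and $\omega>0$, we have $X=1_EX$ and $\hat X=1_E\hat X$.

Let $f\in C_c^\infty(\mathbb R;\mathfrak g)$ and $\phi\in\mathcal H'$. Put $h=\varphi_\lambda f$ and $\eta(\tau)=e^{-i\tau H'}Q1_E\phi$. By Lemma 4 and (4),
$$\langle f\otimes\phi,A_\lambda^+X\Psi\rangle=\langle F(H')a_+^*(h)\eta(0),\Psi\rangle=\int\overline{\hat F(\tau)}\,\langle a_+^*(h_\tau)\eta(\tau),\Psi\rangle\,d\tau .$$
By the second equation in (3),
$$\langle a_+^*(h_\tau)\eta(\tau),\Psi\rangle=\langle f_\tau\otimes\eta(\tau),A_\lambda\Psi\rangle-\int\langle\check f(s-\tau)\otimes\eta(\tau),D_\lambda'^{+}(s)\Psi\rangle\,ds .$$
The first term on the right integrates to $\langle f\otimes\phi,\hat XA_\lambda\Psi\rangle$. Combining this with (9) gives
$$(R_\lambda\Psi)^\vee(s)=D_\lambda^+(s)X\Psi-\int\overline{\hat F(\tau)}\,Q1_Ee^{i\tau H'}D_\lambda'^{+}(s+\tau)\Psi\,d\tau .$$
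Now (10) follows from (7) and the rapid decay of $\hat F$. If $Q=1$, the same computation with the incoming fields gives (10) with $s_-$ as well.

To prove (11), split $w=\rho w+(1-\rho)w$. The second part is annihilated by $\hat X$, so (5) bounds its contribution. For the first part, $\rho w=\sum_\lambda\varphi_\lambda\rho w$ in norm, with $\lambda$ bounded above. Since $a^*$ is bounded on $\mathfrak h\otimes1_{N\le M}\mathcal H'$, this part contributes $\sum_\lambda\langle\rho w,R_\lambda\Psi\rangle$. We conclude by Plancherel's theorem, (10), and
$$\sum_{\lambda\le\Lambda}\lambda^\nu\langle\lambda s_+\rangle^{-2}\le C_\Lambda\langle s_+\rangle^{-\nu},$$
which holds because $0<\nu<2$. ∎

### The bound cloud

Fix $\gamma\in(\frac12,\nu-\frac12)$. Let $\mathfrak v\subset\mathfrak h$ be the closure of $\mathfrak h_0$ in the Hilbert norm
$$\|f\|_{\mathfrak v}^2=\|f\|^2+\|\langle s\rangle^\gamma(\rho f)^\vee\|^2 .$$
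By the Cauchy–Schwarz inequality, $\|w\|_*\le C\|w\|_{\mathfrak v}$ on $\mathfrak v\otimes\mathcal H$.

The next lemma splits the field into a cloud $B\psi_t$, which occupies essentially finitely many modes, and radiation whose $*$-norm tends to zero.

**Lemma 6.** *There is a bounded operator $B:\mathcal H_E\to\mathfrak v\otimes\mathcal H$ with the following properties.*

*(i) For every $\varepsilon>0$ there is an orthogonal projection $p$ of $\mathfrak h$ onto a finite-dimensional subspace of $\mathfrak h_0$ such that $\|(1-p)B\psi\|_{\mathfrak v}\le\varepsilon\|\psi\|$ for all $\psi\in\mathcal H_E$.*

*(ii) If $\phi$ is a linear combination of eigenvectors in $\mathcal H_E$, then $a\phi=B\phi$.*

*(iii) Call $\psi\in\mathcal H_E$ regular if $\psi_t\in D(N^{1/2})$ for $t\ge0$ and $\|a\psi_t-B\psi_t\|_*\to0$ as $t\to\infty$. Every vector in $\operatorname{Ran}1_{(-\infty,E)}(H)$ is a limit of regular vectors.*

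*Proof.* Let $\chi(s)=\int_{-\infty}^s\zeta$, where $\zeta\ge0$ is a Schwartz function of integral $1$ whose Fourier transform is supported in $[-\frac14,\frac14]$. Define $B_\lambda$ by
$$\check B_\lambda(s)=\chi(\lambda s)D_\lambda^+(s)+(1-\chi(\lambda s))D_\lambda^-(s).$$
By (7) and (9),
$$\|\check B_\lambda(s)\|\le C\lambda^\nu\langle\lambda s\rangle^{-2}, \tag{12}$$
$$(A_\lambda\psi-B_\lambda\psi)^\vee(s)=\chi(\lambda s)(A_\lambda^+\psi)^\vee(s)+(1-\chi(\lambda s))(A_\lambda^-\psi)^\vee(s). \tag{13}$$
By (13), $B_\lambda\psi$ is supported in $\lambda/4\le\omega\le9\lambda/4$, and $B_\lambda=A_\lambda$ on $\mathcal H_E$ for $\lambda>\lambda_0$. By (12), the norm of $B_\lambda:\mathcal H_E\to\mathfrak v\otimes\mathcal H$ is at most $C\lambda^{\nu-\gamma-1/2}$. Using this bound for small $\lambda$ and (5) for the tail of large $\lambda$, we see that $B=\sum_\lambda B_\lambda$ converges in operator norm. Statement (ii) follows from (13).

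*Proof of (i).* We first show that $B$ is a norm limit of finite sums $\sum_if_i\otimes T_i$ with $f_i\in\mathfrak h_0$ and $T_i$ bounded. It suffices to do this for each $B_\lambda$.

The function $\check B_\lambda(s)$ is norm continuous in $s$. Let $e_m\uparrow1$ be finite-rank projections on $\mathfrak g$. Then $\|(1-e_m)\check J_\lambda(s)\|\to0$, because $\check J_\lambda(s)\in L^2(S;\mathcal B(\mathcal H))$. By dominated convergence, $\|(1-e_m)\check B_\lambda(s)\|\to0$ too.

In view of (12), $\check B_\lambda$ can therefore be approximated in $L^2(\langle s\rangle^{2\gamma}ds)$, with operator norm values, by finite sums $\sum_i\check f_i(s)\otimes T_i$ with $\check f_i\in C_c^\infty(\mathbb R;\mathfrak g)$. Multiplying by a function in $C_c^\infty((0,\infty))$ that equals $1$ for $\lambda/4\le\omega\le9\lambda/4$, we arrange that $f_i\in\mathfrak h_0$.

Now write $\|f\|_{\mathfrak v}=\|Lf\|$, where $L\ge1$ is self-adjoint in $\mathfrak h$ with domain $\mathfrak v$. The operator $\lceil L\rceil$, obtained by rounding up to integers, defines an equivalent norm and has an orthonormal basis of eigenvectors. The projections $p_m$ onto the first $m$ of them converge strongly to $1$ on $\mathfrak v$. Hence $(1-p_m)B\to0$ in norm.

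Fix a large $m$. Approximate the first $m$ eigenvectors in $\mathfrak v$ by elements of $\mathfrak h_0$, and orthonormalize these in $\mathfrak h$. The resulting projections converge to $p_m$ in $\mathcal B(\mathfrak v)$. This proves (i).

*Proof of (iii).* Let $\psi=F(H)\phi$, with $F$ as in Lemma 5 and $\phi$ a finite sum of vectors $\phi_0\otimes a^*(f_1)\cdots a^*(f_m)\Omega_0$ with $f_i\in\mathfrak h_0$. It suffices to show that such $\psi$ are regular.

The function $(A_\lambda\phi)^\vee$ decays rapidly, and it vanishes for all but finitely many $\lambda$. The same holds for $(F(\hat H)A_\lambda\phi)^\vee$, because $F(\hat H)=\int\hat F(\tau)e^{-i\tau\hat H}d\tau$. So Lemma 5 with $Q=1$ gives
$$\|(A_\lambda\psi)^\vee(s)\|\le C\lambda^\nu\langle\lambda s\rangle^{-2}.$$
By (8), $\|A_\lambda\psi_t\|\le C(1+t)\lambda^{\nu-1/2}$. Together with (5) this shows that $\psi_t\in D(N^{1/2})$.

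Put $z_{\lambda,t}=A_\lambda\psi_t-B_\lambda\psi_t$. Then $a\psi_t-B\psi_t=\sum_{\lambda\le\lambda_0}z_{\lambda,t}$ is supported where $\rho=1$. Hence
$$\|a\psi_t-B\psi_t\|_*\le\sum_{\lambda\le\lambda_0}\int\langle s_+\rangle^{-\nu}\|\check z_{\lambda,t}(s)\|\,ds. \tag{14}$$
By (13), (9) and the Riemann–Lebesgue lemma, for fixed $\lambda$ and $s$,
$$\|\check z_{\lambda,t}(s)\|\le\sum_\pm\|(A_\lambda^\pm\psi)^\vee(s-t)\|\longrightarrow0\qquad(t\to\infty).$$
On the other hand, (8) gives the density bound
$$\|(A_\lambda\psi_t)^\vee(s)\|\le\|(A_\lambda\psi)^\vee(s-t)\|+\|\psi\|\int_{-\infty}^s\|\check J_\lambda(r)\|\,dr\qquad(t\geq0).$$
With (6) and (12), it follows that
$$\|\check z_{\lambda,t}(s)\|\le C\lambda^\nu\langle\lambda(s-t)\rangle^{-2}+C\lambda^\nu\langle\lambda s_-\rangle^{-2}.$$

Since $\sum_{\lambda\le\lambda_0}\lambda^{\nu-1}<\infty$, the first term contributes $o(1)$ to (14): substitute $s\to s+t$ and use dominated convergence. The second term is independent of $t$ and makes a finite contribution to (14). Apply dominated convergence to the minimum of this term and $\|\check z_{\lambda,t}(s)\|$. It shows that (14) tends to zero. ∎

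## 5. Proof of Theorem 3

### A finite-rank projection, and proof of (b)

Given $E$, use (H2) and Lemma 6(i) to choose finite-rank projections $\Pi_{\mathcal K}$ and $p_0$, and an integer $M_0\geq1$, such that
$$\|(1-\Pi_{\mathcal K})1_E\|\le\tfrac1{10},\qquad\|(1-p_0)B\|\le\tfrac1{10},\qquad M_0^{-1/2}\|B\|\le\tfrac1{10}.$$
Here $B$ is viewed as a map into $\mathfrak h\otimes\mathcal H$. The projection $\Pi=\Pi_{\mathcal K}\otimes\Gamma(p_0)1_{N\le M_0}$ on $\mathcal H$ has finite rank, and
$$1-\Pi\le(1-\Pi_{\mathcal K})+d\Gamma(1-p_0)+N/M_0.$$
Therefore, for $\Psi\in D(N^{1/2})\subset\mathcal H'$,
$$\|(1-\Pi)\Psi\|\le\|(1-\Pi_{\mathcal K})\Psi\|+\|(1-p_0)a\Psi\|+M_0^{-1/2}\|a\Psi\|. \tag{15}$$
By Lemma 6(ii), $\|(1-\Pi)\phi\|\le\frac3{10}\|\phi\|$ on the span of the eigenvectors in $\mathcal H_E$. So $\Pi$ is injective on this span, which proves (b).

### Proof of (c)

Suppose that $P\ne0$. Let $E_*<\Sigma$ be the bottom of the spectrum of $H$ on $\operatorname{Ran}P$.

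**Step 1: choices.** We make the following choices, in this order.

1. Fix $E\in(E_*,\Sigma)$, and with it $B$ and $\Pi$.
2. Since $H$ has no eigenvector in $\operatorname{Ran}P$, we have $P1_{E_*+\delta}\to0$ strongly as $\delta\downarrow0$. Fix $\delta\in(0,E-E_*)$ with $\|P1_{E_*+\delta}\Pi\|\le\frac1{10}$.
3. Fix $F\in C_c^\infty((-\infty,E_*+\delta))$ with $0\le F\le1$ and $F=1$ on $[E_*,E_*+\delta/2]$. Put $X=PF(H')$ and $\hat X=PF(\omega+H')$.
4. By Lemma 6(iii), fix a regular unit vector $\psi$ with $\langle\psi,PF(H)\psi\rangle\ge\frac12$.
5. Let $\varepsilon>0$, take $p$ from Lemma 6(i), and put $q=1-p$.

Below, $o(1)$ refers to $t\to\infty$ with all these choices fixed.

For $f\in\mathfrak h_0$, the function $\check f$ decays rapidly. So the partial inner product of $f_\tau$ with $w\in\mathfrak h\otimes\mathcal H'$ has norm at most $C_f\langle\tau\rangle^\nu\|w\|_*$. Using the Fourier representation of $F$, we get
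$$\|pw\|+\|pw\|_*+\|p\hat Xw\|\le C_{p,F}\|w\|_*. \tag{16}$$
Put $u=a\psi_t$. By regularity, (16) and the choice of $p$,
$$\|pu-pB\psi_t\|=o(1),\qquad qu=y+z,\qquad\|y\|_{\mathfrak v}\le\varepsilon,\qquad\|z\|_*=o(1), \tag{17}$$
where $y=qB\psi_t$ and $z=q(u-B\psi_t)$.

**Step 2: removing the radiation.** Identify $\mathcal F\otimes\mathcal F$ with the Fock space over $\mathfrak h\oplus\mathfrak h$, and let $b$ be the annihilation operator of the second factor. For $0\le\alpha\le\pi/2$, let $I_\alpha:\mathcal H\to\mathcal H'$ be the second quantization of the isometry
$$f\mapsto\big((p+q\cos\alpha)f,\ (q\sin\alpha)f\big).$$
Put $\Psi_\alpha=I_\alpha\psi_t$. Then $\Psi_0=\psi_t\otimes\Omega_0$, and
$$a\Psi_\alpha=\big((p+q\cos\alpha)\otimes I_\alpha\big)u,\qquad w_\alpha:=b\Psi_\alpha=\sin\alpha\,(q\otimes I_\alpha)u. \tag{18}$$
We claim that
$$\big|\langle\Psi_{\pi/2},X\Psi_{\pi/2}\rangle-\langle\Psi_0,X\Psi_0\rangle\big|\le C'\varepsilon+o(1), \tag{19}$$
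where $C'$ does not depend on $\varepsilon$ or $p$.

To prove this, first replace $\psi_t$ by $1_{N\le M}\psi_t$. This replaces $u$ by $(1\otimes1_{N<M})u$, which increases none of the norms used below. Now $\Psi_\alpha$ has boundedly many bosons, and
$$\partial_\alpha\Psi_\alpha=b^*qa\Psi_\alpha-a^*qb\Psi_\alpha .$$
We have $bX=\hat Xb$ and $qw_\alpha=w_\alpha$. Therefore
$$\partial_\alpha\langle\Psi_\alpha,X\Psi_\alpha\rangle=2\operatorname{Re}\langle qa\Psi_\alpha,\hat Xw_\alpha\rangle-2\operatorname{Re}\langle a^*w_\alpha,X\Psi_\alpha\rangle .$$
By (11), the last inner product equals $\langle\hat Xw_\alpha,a\Psi_\alpha\rangle$ up to an error of at most $C_F\|w_\alpha\|_*$. The terms containing $qa\Psi_\alpha$ cancel, leaving
$$|\partial_\alpha\langle\Psi_\alpha,X\Psi_\alpha\rangle|\le2\|pa\Psi_\alpha\|\,\|p\hat Xw_\alpha\|+2C_F\|w_\alpha\|_* .$$
By (17) and (18), uniformly in $\alpha$ and $M$,
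$$\|pa\Psi_\alpha\|\le\|B\|+o(1),\qquad\|w_\alpha\|_*\le C\varepsilon+o(1).$$
Using $\|p\hat X\|\le1$ on the part coming from $y$, and (16) on the part coming from $z$,
$$\|p\hat Xw_\alpha\|\le\|y\|+C_{p,F}\|z\|_*\le\varepsilon+o(1).$$
Integrating in $\alpha$ and letting $M\to\infty$ at fixed $t$ proves (19).

**Step 3: contradiction.** Let $\Psi=\Psi_{\pi/2}$. Since $I_\alpha$ acts trivially on $\mathcal K$, we have $\|(1-\Pi_{\mathcal K})\Psi\|\le\frac1{10}$. By (17) and (18),
$$\|(1-p_0)a\Psi\|=\|(1-p_0)pu\|\le\tfrac1{10}+\varepsilon+o(1),\qquad M_0^{-1/2}\|a\Psi\|\le\tfrac1{10}+o(1).$$
So (15) gives $\|(1-\Pi)\Psi\|\le\frac3{10}+\varepsilon+o(1)$.

Since the second field has nonnegative energy, $0\le X\le P1_{E_*+\delta}\otimes1$. By the choice of $\delta$,
$$\langle\Psi,X\Psi\rangle\le\big(\|P1_{E_*+\delta}\Pi\|+\|(1-\Pi)\Psi\|\big)^2\le(\tfrac25+\varepsilon)^2+o(1).$$
But $\langle\Psi_0,X\Psi_0\rangle=\langle\psi,PF(H)\psi\rangle\ge\frac12$ for every $t$. Letting $t\to\infty$ and then $\varepsilon\downarrow0$ in (19) yields $\frac12\le\frac4{25}$. This contradiction proves that $P=0$.

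### Proof of (d)

Put $\zeta_{M,t}=e^{it(H-E_\phi)}a^*(f_{1,t})\cdots a^*(f_{m,t})1_{N\le M}\phi$. We show by induction on $m$ that
$$\lim_{M\to\infty}\limsup_{t\to\infty}\|\zeta_{M,t}-\eta\|=0.$$
The case $m=0$ is clear.

Since $a(f_t)1_{N\le M}\phi\to0$, normal ordering gives $\lim_t\|\zeta_{M,t}\|\le\|\eta\|$. Let $\zeta'_{M,t}$ and $\eta'$ be the corresponding vectors with $f_1$ omitted. By (a) and the induction hypothesis, in the iterated limit,
$$\langle\eta,\zeta_{M,t}\rangle=\langle e^{itH}a(f_{1,t})\eta_t,\zeta'_{M,t}\rangle\longrightarrow\langle a_+(f_1)\eta,\eta'\rangle=\|\eta\|^2 .$$
This proves the first assertion.

Together with (c), it shows that for large $|t|$ the vector $\psi_t$ is within any prescribed distance of vectors with a bounded number of bosons. On bounded time intervals the orbit is compact. Tightness follows. ∎

## 6. The models

If $\Sigma=\inf\operatorname{spec}H$, then $\mathcal D=\{0\}$ and Theorem 1 is vacuous, so we exclude this case.

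### Two preliminary facts

**Localization.** We recall the argument of [BFS1, Gr] in order to see that it is uniform in $\kappa$. Let $h$ be $H_{\rm PF}$, $H_\kappa$ or $H_\kappa+T$. Suppose that $h+U\ge E+3\delta$, where $U=R1_{|x|\le R}$ and $\delta>0$.

For $\ell(x)=\sqrt\delta\min(|x|,M)$ we have $\operatorname{Re}(e^\ell he^{-\ell})\ge h-\delta$. Hence
$$\|e^\ell(h+U-z)^{-1}e^{-\ell}\|\le1/\delta\qquad(\operatorname{Re}z\le E+\delta).$$
Let $F\in C_c^\infty((-\infty,E+\delta))$. Then $F(h)=F(h)-F(h+U)$. The Helffer–Sjöstrand formula expresses this difference as an integral of $(h+U-z)^{-1}U(h-z)^{-1}$. Letting $M\to\infty$ gives
$$\|e^{\sqrt\delta|x|}F(h)\|\le C(F,R,\delta). \tag{20}$$
This bound passes to norm resolvent limits. Thus, for all our Hamiltonians, $\langle x\rangle^m1_E$ is bounded for every $m$ and every $E<\Sigma$. The convergence $H_\kappa+T\to H^\mu$ needed here is verified below.

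**Dressing.** Let $x\mapsto h_x\in\mathfrak h$ be continuous, with $\|h_x\|\le C\langle x\rangle$. Then
$$W(h_x)^*a(f_t)W(h_x)=a(f_t)+\langle f_t,h_x\rangle .$$
The last term tends to zero locally uniformly in $x$. By (20) it tends to zero in norm on $\mathcal H_E$. The same holds for $a^*$. So $W(h_x)$ intertwines the asymptotic fields of $H$ and of $W(h_x)HW(h_x)^*$. Consequently (a)–(c) hold for one of these operators if and only if they hold for the other, and the proof of (d) applies to both.

### Proof of Theorem 1 for the Nelson model

Under the scaling $x=2x'$, $k=k'/2$, the operator $H_\kappa-\frac12H_f$ becomes $\frac14H_{2\kappa}$ with $(V,g)$ replaced by $(4V(2\,\cdot),2g)$, plus the constant
$$ng^2\int_{|k|<\kappa}\frac1{|k|}\Big(\frac1{|k|+k^2/2}-\frac1{|k|/2+k^2/2}\Big)dk .$$
This constant is bounded in $\kappa$. The uniform lower bound of [MM] therefore gives
$$H_f\le2H_\kappa+C\quad\text{for all }\kappa,\qquad\text{and hence}\qquad H_f\le2H_{\rm N}+C. \tag{21}$$

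The operator $T$ in (2) satisfies $\|T(H_f+1)^{-1/2}\|\le C\mu^{1/2}$. By (21) it is infinitesimally bounded with respect to $H_{\rm N}$, and with respect to $H_\kappa$ uniformly in $\kappa$. So $H^\mu$ is self-adjoint on $D(H_{\rm N})$ and satisfies (H1). By the resolvent identity, $H_\kappa+T\to H^\mu$ as $\kappa\to\infty$ and $H^\mu\to H_{\rm N}$ as $\mu\downarrow0$, both in the norm resolvent sense.

The norm $\|1_{-\Delta>M}(H_\kappa+T+i)^{-1}\|$ tends to zero as $M\to\infty$. This property passes to the norm limit $H^\mu$. Together with (20), it gives (H2).

For $f\in\mathfrak h_0$ and $\kappa>\max\operatorname{supp}f$, the commutation relations give (3) for $H_\kappa+T$ on its domain. The current is $v_x-\omega c$, which in polar coordinates reads
$$j(\omega,\sigma)=g\,\omega^{1/2}\sum_l\big(e^{-i\omega\sigma\cdot x_l}-\theta(\omega/\mu)\big),\qquad j^\dagger=\bar j .$$
It is independent of $\kappa$ and bounded in $x$.

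Apply these identities to $(H_\kappa+T+i)^{-1}\phi$ and let $\kappa\to\infty$. The terms containing $a^\sharp$ are bounded by (21), so they converge weakly to the corresponding terms for $H^\mu$. This proves (3) for $H^\mu$. Finally,
$$|\partial_\omega^mj|\le C\omega^{3/2-m}\langle x\rangle^3\qquad(\omega\le1,\ m\le3).$$
By (20), (H3) holds with $\nu=3/2$. So Theorem 3 applies to $H^\mu$.

It remains to identify $H^\mu$. Let $c^\Lambda=1_{|k|\ge\Lambda}c\in\mathfrak h$. Then $W(c^\Lambda)H_{\rm N}W(c^\Lambda)^*=H_{\rm N}+T^\Lambda$, where $T^\Lambda$ is defined as in (2) with $c^\Lambda$ in place of $c$. Indeed, this identity holds for $H_\kappa$ and passes to the limit. As $\Lambda\downarrow0$, the right side converges to $H^\mu$ in the norm resolvent sense. The same is true with $R1_{|x|\le R}$ added, so $H_{\rm N}$ and $H^\mu$ have the same threshold.

For small $k$ we have $|\beta_x(k)-c(k)|\le C\langle x\rangle|k|^{-1/2}$. So $h_x=\beta_x-c$ is a dressing function as above. Since $\langle\beta_x,c^\Lambda\rangle$ is real,
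$$W(1_{|k|\ge\Lambda}\beta_x)W(c^\Lambda)^*=W(1_{|k|\ge\Lambda}h_x)\longrightarrow W(h_x)\quad\text{strongly}.$$
Hence $\widetilde H_{\rm N}=W(h_x)H^\mu W(h_x)^*$. This proves Theorem 1 for $\widetilde H_{\rm N}$, and the first sentence of Theorem 2. ∎

### Proof of Theorem 1 for non-relativistic QED

Let $H=H_{\rm PF}$. Since $D(H)=D(-\Delta+H_f)$, the bound (20) and the Cauchy–Schwarz inequality show that $\langle x\rangle^m\nabla1_E$ and $\langle x\rangle^mH_f^{1/2}1_E$ are bounded for all $m$. So is $\langle x\rangle^m\pi_l1_E$.

Put $\bar x=\sum_lx_l$ and $h_x=ig\,G_0\cdot\bar x$, so that $W=W(h_x)=e^{ig\bar x\cdot\mathbf A(0)}$. We verify (H1)–(H3) for $WHW^*$. We have
$$\|H_f^{1/2}W\psi\|\le\|H_f^{1/2}\psi\|+C\||x|\psi\|,\qquad W^*(-i\nabla_l)W=-i\nabla_l+g\mathbf A(0).$$
Thus $H_f^{1/2}W1_E$, $\nabla W1_E$ and $|x|W1_E$ are bounded. This gives (H1) and (H2).

The commutation relations and $\operatorname{div}_yG_y=0$ give (3) for $H$ on $D(H)$, with the current
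$$g\sum_l\big(2G_{x_l}\cdot\pi_l-i\,\mathbf s_l\cdot(k\times G_{x_l})\big).$$
Also, for $\psi\in\mathcal D$,
$$e^{itH}\bar x\psi_t=\bar x\psi+2\sum_l\int_0^te^{irH}\pi_l\psi_r\,dr,$$
as one sees by replacing $\bar x$ with $\bar x\langle\delta x\rangle^{-1}$ and letting $\delta\downarrow0$.

It follows that $W^*a(f)W=a(f)+\langle f,h_x\rangle$ and its adjoint satisfy (3) with
$$j=g\sum_l\Big(2(G_{x_l}-G_0)\cdot\pi_l-i\omega\,G_0\cdot x_l-i\,\mathbf s_l\cdot(k\times G_{x_l})\Big),$$
and with $j^\dagger$ its formal adjoint, which has the same form.

In polar coordinates, $G_y=\omega^{1/2}\xi(\omega)\,\mathbf e(\sigma)e^{-i\omega\sigma\cdot y}$. Each term of $j$ contains an additional factor $\omega$ or $e^{-i\omega\sigma\cdot x_l}-1$. By the weighted bounds above, the currents $Wj^\sharp W^*$ satisfy (H3) with $\nu=3/2$. Theorem 3 applies to $WHW^*$, and the dressing remark gives Theorem 1 for $H$. ∎

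### Proof of Theorem 2

By the Weyl relations, the propagator $W(c-c_t)e^{-itH_\kappa}$ has the time-dependent generator
$$H_\kappa-\Phi(\omega(c-c_t))-2\operatorname{Re}\int\overline{(c-c_t)}\,v_x\,dk-\Phi(\omega c_t),$$
up to a real scalar independent of $\kappa$. Up to another such scalar, this equals $H_\kappa+T+U_t$, where
$$U_t(x)=8\pi ng^2\sum_l\int_0^\infty\cos(t\omega)\,\theta(\omega/\mu)\Big(\frac{\sin\omega|x_l|}{\omega|x_l|}-1\Big)d\omega .$$
The function $U_t$ is bounded. Rescale $\omega$ by $\mu$ and integrate by parts twice. The boundary terms vanish, and we obtain
$$|U_t(x)|\le C\mu^3|x|^2\langle\mu t\rangle^{-2}. \tag{22}$$

Absorb the scalars into a phase, and put $Y(t)=e^{-i\vartheta(t)}W(c-c_t)e^{-itH_{\rm N}}$. Duhamel's formula for finite $\kappa$ passes to the limit and gives
$$e^{itH^\mu}Y(t)=1-i\int_0^te^{irH^\mu}U_rY(r)\,dr. \tag{23}$$
We have $\|U_rY(r)\psi\|=\|U_re^{-irH_{\rm N}}\psi\|$. If $\psi\in\operatorname{Ran}1_{(-\infty,E]}(H_{\rm N})$ with $E<\Sigma$, this is integrable in $r$ by (20) and (22). Hence
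$$Z_\mu\psi=\lim_{t\to\infty}e^{itH^\mu}Y(t)\psi$$
exists, and $\|Z_\mu\psi-\psi\|\le C_E\mu^2\|\psi\|$. By density, $Z_\mu$ extends to the required isometry.

If $\Sigma=\infty$, the adjoint of (23) converges strongly for the same reason, so $Z_\mu$ is unitary. The last assertion of the theorem follows from $Z_\mu\psi\to\psi$ and the norm resolvent convergence $H^\mu\to H_{\rm N}$. ∎
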